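\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Div}{\operatorname{div}}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\setlist{leftmargin=*}
\numberwithin{equation}{section}

\begin{document}
\title[Expanders with full holonomy and a flat tangent cone]{Expanding Ricci solitons with full holonomy and a flat K\"ahler tangent cone at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
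In every real dimension $2n\geq4$, we construct smooth simply connected expanding gradient Ricci solitons with holonomy $SO(2n)$ that are asymptotic to flat K\"ahler cones $\C^{n}/\Gamma$. They have positive scalar curvature and are strictly linearly stable. In dimension four, the underlying manifolds carry no asymptotically conical expanding gradient K\"ahler--Ricci soliton.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
An \emph{expanding gradient Ricci soliton}, or \emph{expander}, is a complete Riemannian manifold $(M,\,g)$ together with a smooth function $f$, the \emph{soliton potential}, such that
\begin{equation}\label{soliton}
\Ric_{g}=\nabla^{2}f-\frac{1}{2}g.
\end{equation}
If $g$ is K\"ahler, then \eqref{soliton} forces $\nabla f$ to be real holomorphic, and we speak of a \emph{K\"ahler expander}. An asymptotically conical (AC) expander generates a self-similar Ricci flow whose initial condition is its tangent cone at infinity. One may therefore ask how much of the special geometry of a cone survives in the expanders that come out of it.

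The K\"ahler expanders are well understood. Feldman--Ilmanen--Knopf \cite{FIK} found examples asymptotic to the flat cones $\C^{n}/\Z_{k}$, $k>n$, and Siepmann \cite{Siepmann} treated more general Ricci-flat K\"ahler cones. By Conlon--Deruelle \cite{CD} and Conlon--Deruelle--Sun \cite{CDS}, a K\"ahler cone admits an AC K\"ahler expander precisely when its canonical model is smooth. Non-K\"ahler expanders with a Ricci-flat tangent cone were constructed by Angenent--Knopf \cite{AK}, but their cones, whose links are products of spheres, are not K\"ahler.

Bamler--Chen--Conlon \cite{BCC} recently showed that a four-dimensional expander with a K\"ahler tangent cone can fail to be K\"ahler. They begin with a K\"ahler expander asymptotic to a flat cone, observe that this cone has a second complex structure, and deform it through cones that are K\"ahler for the second structure only. The expander follows the deformation by the theory of Bamler--Chen \cite{BC} and a stability theorem of Naff--Ozuch \cite{NO}, since extended to all dimensions by Lavoyer--Thompson \cite{LT}. Their example is thus a small perturbation of a K\"ahler expander on the same manifold, and it is essential to their argument that the deformed cone is not flat.

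This leaves open whether a curvature condition on the cone, such as Ricci-flatness, forces an expander to be K\"ahler. We show that, in every complex dimension $n\geq2$, not even flatness does.

\subsection{Result}
Fix positive integers $a,\,b$ and let $n=a+b$. For an integer $m\geq2$, set $p:=m^{2}+1$ and let $\Gamma_{m}\subset U(n)$ be the cyclic group generated by
$$\operatorname{diag}\left(e^{\frac{2\pi i}{p}}I_{a},\,e^{\frac{2\pi im}{p}}I_{b}\right).$$
It acts freely away from the origin. We write $\mathcal{C}_{m}:=(\C^{n}\setminus\{0\})/\Gamma_{m}$, with flat K\"ahler cone metric $g_{0}$ and radius function $r$.

\begin{mtheorem}\label{main}
Let $n=a+b\geq2$. For every sufficiently large $m$, the flat K\"ahler cone $(\mathcal{C}_{m},\,g_{0})$ is the tangent cone of a smooth, simply connected, one-ended AC expander $(M,\,g)$ of real dimension $2n$ with the following properties.
\begin{enumerate}[label=\textnormal{(\alph*)}]
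\item The holonomy group of $g$ is $SO(2n)$. In particular, $g$ is not K\"ahler.
\item For every $\theta<\frac{1}{4}$, the difference $g-g_{0}$ is $O(e^{-\theta r^{2}})$ at infinity, together with all of its derivatives.
\item $g$ has positive scalar curvature and is strictly linearly stable.
\item If $n=2$, then $M$ is the plumbing of the two plane bundles over $S^{2}$ with Euler numbers $m$ and $-m$. It carries no AC K\"ahler expander, for any tangent cone and either orientation.
\end{enumerate}
Moreover, no smooth AC K\"ahler expander has tangent cone isometric to $(\mathcal{C}_{m},\,g_{0})$.
\end{mtheorem}

Theorem \ref{main} contains the main theorem of \cite{BCC} and strengthens it in three ways: the dimension is arbitrary, the cone is flat, and in dimension four there is a topological obstruction to being K\"ahler.\footnote{Simple connectivity matters here. For $k\geq2$, the map $(z,\,w)\mapsto(-\bar{w},\,\bar{z})$ induces a free antiholomorphic isometric involution of the expander of \cite{FIK} on $\mathcal{O}(-2k)\to\mathbb{P}^{1}$ with flat tangent cone. The quotient is not K\"ahler and has a flat K\"ahler tangent cone, but it is locally K\"ahler.} By (c), adding stability and positive scalar curvature to the hypotheses does not restore K\"ahlerity. When $a$ and $b$ are even, conjugating half of the coordinates in each block places $\Gamma_{m}$ in $Sp(n/2)$, so the cone is even hyper-K\"ahler. Our method gives no explicit lower bound on $m$, and we do not determine which other flat cones admit smooth expanders.

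The proof is a gluing construction. From \cite{BCC} we borrow the idea of using both of the complex structures $(i,\,i)$ and $(i,\,-i)$ on a flat cone. For each of them there is an explicit, singular K\"ahler expander asymptotic to $\mathcal{C}_{m}$, obtained by removing a solid ellipsoid and collapsing a circle action along its boundary. For large $m$, the two ellipsoids are long and thin and cross almost orthogonally. We remove both, which deletes the singular set of each soliton, and superpose the two metrics. Near the crossing, the result is modelled on a product of two cigar solitons and a flat factor. This product is strictly stable, and the rest of the manifold is controlled by the stability inequality of \cite{LT}. These two facts allow us to perturb to an exact solution.

\section{Preliminaries}

\subsection{Asymptotically conical expanders}

\begin{definition}
An expander $(M,\,g)$ is \emph{asymptotically conical} with \emph{tangent cone} a Riemannian cone $(\mathcal{C},\,g_{0})$ if the complement of a compact subset of $M$ can be identified with some $\{r>r_{0}\}\subset\mathcal{C}$ in such a way that $|(\nabla^{g_{0}})^{k}(g-g_{0})|_{g_{0}}=O(r^{-\delta-k})$ for some $\delta>0$ and all $k\geq0$.
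\end{definition}

\begin{theorem}[{\cite[Theorem A and Corollary B]{CDS}}]\label{cds}
The tangent cone of an AC K\"ahler expander $(M,\,g)$ is a K\"ahler cone, and $M$ is a resolution of it which coincides with its canonical model. In particular, this canonical model is smooth.
\end{theorem}

\subsection{The cones $\mathcal{C}_{m}$}
The next lemma, with Theorem \ref{cds}, gives the last sentence of Theorem \ref{main}.

\begin{lemma}\label{nomodel}
For every $g_{0}$-parallel orthogonal complex structure on $\mathcal{C}_{m}$, the canonical model is singular.
\end{lemma}

\begin{proof}
Such a structure lifts to a constant one on $\R^{2n}$ that commutes with $\Gamma_{m}$. In suitable unitary coordinates, a generator of $\Gamma_{m}$ is then diagonal with weights $c=(c_{1},\ldots,c_{n})$, where $c_{j}\in\{\pm1,\,\pm m\}$, $c_{1}=1$, and $c_{n}=\pm m$. The cone is the toric variety of the positive orthant for the lattice $\Lambda=\Z^{n}+\Z\frac{c}{p}$. Let $\Lambda_{+}$ be the set of non-zero lattice points in the closed orthant. The fan of the canonical model consists of the cones over the bounded faces of the convex hull of $\Lambda_{+}$ \cite[Section 11.4]{CLS}. If this fan were smooth, then every point of $\Lambda_{+}$ would be a sum of vertices of the hull.

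Let $v\in\Lambda\cap(0,\,1)^{n}$ be the fractional part of $\frac{c}{p}$ if $c_{n}=-m$, and of $-\frac{mc}{p}$ if $c_{n}=m$. One entry of $v$ equals $\frac{1}{p}$, and another, say the $k$-th, equals $1-\frac{m}{p}>\frac{1}{2}$. Thus $v$ is the midpoint of $e_{k},\,2v-e_{k}\in\Lambda_{+}$, and is not a vertex. Nor is $v$ a sum of two points of $\Lambda_{+}$. Indeed, one summand would have a zero entry. As the $c_{j}$ are coprime to $p$, it would lie in $\Z^{n}\cap[0,\,1)^{n}=\{0\}$.
\end{proof}

\subsection{The weighted Lichnerowicz operator}
Given a metric $g$ and a function $f$, let $\Delta_{f}:=\Delta+\nabla_{\nabla f}$. On symmetric $2$-tensors, define
$$L_{g,f}:=\Delta_{f}+2\Rm,\qquad Q_{g,f}(h):=\int\left(|\nabla h|^{2}-2\langle\Rm(h),\,h\rangle\right)e^{f}dv_{g},$$
with the sign convention $\Rm(g)=\Ric$. An expander is \emph{strictly linearly stable} \cite{Der} if $Q_{g,f}(h)\geq\lambda\int|h|^{2}e^{f}dv_{g}$ for some $\lambda>0$ and all compactly supported $h$.

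We need two standard facts. For any function $\varphi$ and compactly supported tensor $h$, expanding $\int|\nabla h+d\varphi\otimes h|^{2}e^{f}dv_{g}\geq0$ gives the Hardy inequality
\begin{equation}\label{hardy}
\int|\nabla h|^{2}e^{f}dv_{g}\geq\int\left(\Delta_{f}\varphi-|\nabla\varphi|^{2}\right)|h|^{2}e^{f}dv_{g}.
\end{equation}
If $\sum\chi_{j}^{2}=1$, then we have the IMS localisation formula
\begin{equation}\label{ims}
Q_{g,f}(h)=\sum_{j}Q_{g,f}(\chi_{j}h)-\int\sum_{j}|\nabla\chi_{j}|^{2}|h|^{2}e^{f}dv_{g}.
\end{equation}

The following is due to Lavoyer--Thompson \cite[Section 4.2]{LT}. We recall their argument to make clear that completeness is not required.

\begin{lemma}\label{kstable}
Let $g$ be a K\"ahler metric, not necessarily complete, satisfying \eqref{soliton} with $\Delta f\geq2$. Then $Q_{g,f}(h)\geq\int|h|^{2}e^{f}dv_{g}$ for all compactly supported $h$.
\end{lemma}

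\begin{proof}
The operator $L_{g,f}$ preserves the $J$-invariant and the $J$-anti-invariant tensors. On the former, viewed as $(1,\,1)$-forms, the Weitzenb\"ock formula and \eqref{soliton} give $-L_{g,f}=dd_{f}^{*}+d_{f}^{*}d+1$, where $d_{f}^{*}$ is the adjoint of $d$ with respect to $e^{f}dv_{g}$ \cite[Section 3.1]{LT}. On the latter, $Q_{g,0}\geq0$ on any K\"ahler manifold, by a formula going back to Koiso \cite{Koiso}; see \cite[Section 3.2]{LT}. For these tensors we conclude from the identity
$$Q_{g,f}(h)=Q_{g,0}(e^{f/2}h)+\int\left(\tfrac{1}{2}\Delta f+\tfrac{1}{4}|\nabla f|^{2}\right)|h|^{2}e^{f}dv_{g}.\qedhere$$
\end{proof}

\subsection{The cigar}
Write points of $\Sigma:=\C$ as $\zeta=\sqrt{\ell}e^{i\psi}$. Hamilton's cigar metric
$$g_{\Sigma}:=\frac{d\ell^{2}}{1-e^{-\ell}}+4(1-e^{-\ell})d\psi^{2}$$
has bounded geometry and satisfies
\begin{equation}\label{cigar}
\Ric=\nabla^{2}\ell=\tfrac{1}{2}e^{-\ell}g_{\Sigma},\qquad|\nabla\ell|^{2}=1-e^{-\ell},\qquad2\langle\Rm(h),\,h\rangle\leq e^{-\ell}|h|^{2}.
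\end{equation}
It has the same area form as the cylinder $g_{\mathrm{cyl}}:=d\ell^{2}+4d\psi^{2}$. On $\{\ell\geq1\}$, the two metrics differ by $O(e^{-\ell})$ with all derivatives.

\subsection{K\"ahler expanders outside an ellipsoid}\label{ellipsoid}
The metrics below belong to the Hamiltonian $2$-form ansatz of \cite{ACG}, which has been applied to solitons in \cite{AC,Cif,LTF}. For equal $\beta_{j}$ they appear in \cite{FIK}. We claim no novelty for them, but verify directly the properties that we use.

On $(\C^{n},\,J)$, write $z_{j}=2\sqrt{x_{j}}e^{i\theta_{j}}$, so that $g_{0}=\sum(x_{j}^{-1}dx_{j}^{2}+4x_{j}d\theta_{j}^{2})$, and let $u:=\frac{r^{2}}{4}=\sum x_{j}$. Given $\beta_{1},\ldots,\beta_{n}>0$, the equation
\begin{equation}\label{xi}
\sum_{j}\frac{x_{j}}{\beta_{j}+\xi}=1
\end{equation}
defines a smooth function $\xi\geq0$ on the exterior $\{\sum x_{j}/\beta_{j}\geq1\}$ of an ellipsoid. Set
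$$v_{j}:=\frac{x_{j}}{\beta_{j}+\xi},\qquad D:=\sum_{j}\frac{x_{j}}{(\beta_{j}+\xi)^{2}},\qquad\epsilon:=e^{-\xi}\prod_{j}\frac{\beta_{j}}{\beta_{j}+\xi}.$$
Then $\p_{x_{j}}\xi=\frac{1}{D(\beta_{j}+\xi)}$, $|d\xi|_{g_{0}}^{2}=D^{-1}$, and $d^{c}\xi:=g_{0}(J\nabla^{g_{0}}\xi,\,\cdot)=\frac{2}{D}\sum v_{j}d\theta_{j}$. By \eqref{xi} and Cauchy--Schwarz,
\begin{equation}\label{uD}
D^{-1}\leq u\leq\max_{j}\beta_{j}+\xi.
\end{equation}
On $\{\xi>0\}$, define
\begin{equation}\label{gbeta}
g_{\beta}:=g_{0}+D\left(\frac{\epsilon}{1-\epsilon}d\xi^{2}-\epsilon(d^{c}\xi)^{2}\right).
\end{equation}

\begin{lemma}\label{explicit}
The metric $g_{\beta}$ is K\"ahler, with the same K\"ahler form as $g_{0}$, and satisfies \eqref{soliton} with $f=u$. Moreover, $|\nabla u|^{2}=u-\frac{\epsilon}{D}$ and $\Delta u=n+\frac{\epsilon}{D}$.
\end{lemma}

\begin{proof}
It suffices to work where all $x_{j}>0$. Writing $\p_{j}=\p_{x_{j}}$, we have $g_{\beta}=\sum(G_{ij}dx_{i}dx_{j}+4H_{ij}d\theta_{i}d\theta_{j})$, where
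$$G_{ij}=\frac{\delta_{ij}}{x_{i}}+\frac{\epsilon D}{1-\epsilon}\p_{i}\xi\,\p_{j}\xi,\qquad H_{ij}=x_{i}\delta_{ij}-\frac{\epsilon}{D}v_{i}v_{j}.$$
These matrices are mutually inverse, and the $1$-forms $\sum_{j}G_{ij}dx_{j}=\frac{dx_{i}}{x_{i}}+\frac{\epsilon}{1-\epsilon}\frac{d\xi}{\beta_{i}+\xi}$ are closed. Hence $g_{\beta}$ is toric K\"ahler with K\"ahler form $2\sum dx_{j}\wedge d\theta_{j}$. Direct differentiation gives
$$\sum_{i}v_{i}\p_{i}\xi=1,\qquad\sum_{i}v_{i}\p_{i}v_{j}=0,\qquad\sum_{i}\p_{i}\left(\frac{v_{i}}{D}\right)=\frac{1}{D}\sum_{i}\frac{1}{\beta_{i}+\xi}.$$
Since $\sum v_{i}=1$, it follows that
$$\Delta_{u}x_{j}=\sum_{i}(\p_{i}H_{ij}+H_{ij})=1+x_{j}-\frac{v_{j}}{D}\left(\epsilon'+\epsilon\sum_{i}\frac{1}{\beta_{i}+\xi}+\epsilon\right)=1+x_{j}.$$
The $x_{j}$ are Killing potentials with commuting gradients, so $d(\Delta_{u}x_{j})=2(\nabla^{2}u-\Ric)(\nabla x_{j},\,\cdot)$. The Hermitian tensor $\nabla^{2}u-\Ric-\frac{1}{2}g_{\beta}$ therefore annihilates every $\nabla x_{j}$, and so vanishes. Finally, $|\nabla u|^{2}=\sum H_{ij}$ and $\Delta u+|\nabla u|^{2}=n+u$.
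\end{proof}

The metric closes up along the ellipsoid in the direction of the Killing field
\begin{equation}\label{K}
K:=\frac{1}{\sigma}\sum_{j}\frac{1}{\beta_{j}}\p_{\theta_{j}},\qquad\sigma:=1+\sum_{j}\frac{1}{\beta_{j}}.
\end{equation}

\begin{lemma}\label{cap}
Near a point of $\{\xi=0\}$, choose coordinates $(\xi,\,\psi,\,t)\in\R\times\R\times\R^{2n-2}$ with $K=\p_{\psi}$, and give $\psi$ period $2\pi$. Then $g_{\beta}$ extends across $\{\xi=0\}$ as a smooth K\"ahler metric in the coordinates $(\zeta=\sqrt{\xi}e^{i\psi},\,t)$.

Suppose in addition that, for some constant $\lambda>0$ and small $\delta$, the data $(\lambda g_{0},\,d^{c}\xi,\,\epsilon)$ are $\delta$-close in $C^{k+2}$ to $(d\xi^{2}+4d\psi^{2}+|dt|^{2},\,2d\psi,\,e^{-\xi})$. Then $\lambda g_{\beta}$ is $C_{k}\delta$-close in $C^{k}$ to $g_{\Sigma}+|dt|^{2}$.
\end{lemma}

\begin{proof}
Let $g^{\perp}$ be the part of $g_{0}$ orthogonal to $\nabla^{g_{0}}\xi$ and $J\nabla^{g_{0}}\xi$, so that
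$$g_{\beta}=g^{\perp}+D\left(\frac{d\xi^{2}}{1-\epsilon}+(1-\epsilon)(d^{c}\xi)^{2}\right).$$
Along $\{\xi=0\}$ we have $K=\frac{2D}{\sigma}J\nabla^{g_{0}}\xi$. Hence $g^{\perp}(K,\,\cdot)=O(\xi)$, $g^{\perp}(K,\,K)=O(\xi^{2})$, and $d^{c}\xi(K)=\frac{2}{\sigma}+O(\xi)$. As $1-\epsilon=\sigma\xi+O(\xi^{2})$, we find that
$$g_{\beta}=\frac{4D}{\sigma}|d\zeta|^{2}+\mathcal{B}(d\xi,\,\xi d\psi,\,dt),$$
where $\mathcal{B}$ is a quadratic form with coefficients smooth in $(\xi,\,t)$ that is positive-definite in $dt$ at $\xi=0$. The forms $d\xi$ and $\xi d\psi$ are smooth in $\zeta$ and vanish at $\zeta=0$, so the metric extends. Its complex structure is parallel away from a submanifold of codimension two, and so extends as well. The coefficients of $\mathcal{B}$ are obtained from the data by algebraic operations and at most two divisions by $\xi$, which gives the second assertion.
\end{proof}

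We say that charts defined on a ball of fixed radius are \emph{uniform} for a family of metrics if, in these charts, the metrics are uniformly equivalent to the Euclidean one and their derivatives of each order are uniformly bounded.

\begin{lemma}\label{uniform}
Suppose that $\min\beta_{j}$ is large in terms of $n$. Then about each point $q$ there is a chart for $u(q)g_{\beta}$, uniform in $q$ and $\beta$, in which the derivatives of positive order of the $x_{j}$ are uniformly bounded. It has the following form.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $\xi(q)\geq\frac{1}{2}$, it is a rescaled Euclidean chart, and in it $u(q)(g_{\beta}-g_{0})=O(e^{-\xi})$ with all derivatives.
\item If $\xi(q)<\frac{1}{2}$, it is a rescaled part of a chart as in Lemma \ref{cap}, coming from a box $\{0\leq\xi<1,\,|\psi|\leq\pi,\,|t|<1\}$ embedded in $\C^{n}$.
\end{enumerate}
In particular, $|\Rm_{g_{\beta}}|\leq Cue^{-\xi}\leq C\max\beta_{j}$.
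\end{lemma}

\begin{proof}
Let $\delta:=1/\min\beta_{j}$. Substitute $z=q+D(q)^{1/2}\omega$ in \eqref{xi}, subtract the same equation at $q$, and divide by $D(q)$. The result reads
$$\xi-\xi(q)=\langle\nu,\,\omega\rangle+O(\delta),$$
where $\nu$ is the unit normal at $q$ to the level set of $\xi$, and the error is $O(\delta)$ in every $C^{k}$ for bounded $(\omega,\,\xi-\xi(q))$. By the implicit function theorem, the same expansion holds for $\xi$ as a function of $\omega$. If $\xi(q)\geq\frac{1}{2}$, then \eqref{gbeta} shows that $D(q)^{-1}(g_{\beta}-g_{0})=O(e^{-\xi})$ with all $\omega$-derivatives on $\{|\omega|<\frac{1}{8}\}$. If $\xi(q)<\frac{1}{2}$, then in the $\omega$-coordinates $K=2J\nu+O(\delta)$. We can therefore choose $(\xi,\,\psi,\,t)$ to be $O(\delta)$-close to affine functions of $\omega$, and Lemma \ref{cap} applies with $\lambda=D(q)^{-1}$.

In both cases we obtain uniform charts for $D(q)^{-1}g_{\beta}$, in which the derivatives of positive order of $x_{j}$ are $O((uD)^{1/2}(q))$. Now dilate by the factor $(uD)^{1/2}(q)$, which is at least $1$ by \eqref{uD}. The final inequality also follows from \eqref{uD}.
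\end{proof}

\section{Proof of Theorem \ref{main}}

Throughout, $m$ is large. Unless we say otherwise, constants depend only on $n$ and on the number of derivatives taken. ``Invariant'' means invariant under $U(a)\times U(b)$.

For $(z,\,w)\in\C^{a}\times\C^{b}$, let $x:=\frac{|z|^{2}}{4}$ and $y:=\frac{|w|^{2}}{4}$, so that $u=x+y$. Let $e_{1}$ and $e_{2}$ generate the scalar rotations of $z$ and $w$ with period $2\pi$, and set
$$K_{1}:=\frac{me_{1}-e_{2}}{p},\qquad K_{2}:=\frac{e_{1}+me_{2}}{p}.$$
Then
\begin{equation}\label{lattice}
e_{1}=mK_{1}+K_{2},\qquad e_{2}=mK_{2}-K_{1},
\end{equation}
and $(\Z K_{1}\oplus\Z K_{2})/(\Z e_{1}\oplus\Z e_{2})=\Gamma_{m}$. Thus $K_{1}$ and $K_{2}$ form an integral basis for a $2$-torus $T$ acting on $\mathcal{C}_{m}$, freely where $z,\,w\neq0$. Define
\begin{align*}
\ell_{1}&:=x+\frac{y}{m}-A_{1},&A_{1}&:=\frac{p-am-b}{m},\\
\ell_{2}&:=y+\frac{x}{m}-A_{2},&A_{2}&:=\frac{p-bm-a}{m},
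\end{align*}
and $s:=\ell_{1}+\ell_{2}$. Then
\begin{equation}\label{us}
u=u_{0}+\frac{m}{m+1}s\qquad\textrm{for a constant $u_{0}=2m+O(1)$}.
\end{equation}

Our manifold is obtained from $\{\ell_{1},\,\ell_{2}\geq0\}\subset\mathcal{C}_{m}$ by collapsing the orbits of $K_{i}$ along $\{\ell_{i}=0\}$. As in Lerman's cutting construction \cite{Lerman}, we set
$$M:=\left\{(q,\,\zeta_{1},\,\zeta_{2})\in\mathcal{C}_{m}\times\C^{2}:\ell_{i}(q)=|\zeta_{i}|^{2}\right\}/T,$$
where $\exp(\psi_{1}K_{1}+\psi_{2}K_{2})$ multiplies $\zeta_{i}$ by $e^{-i\psi_{i}}$. The set $\{\ell_{1},\,\ell_{2}>0\}\subset\mathcal{C}_{m}$ is identified with a dense open subset of $M$ with compact complement.

\begin{claim}\label{topology}
$M$ is a smooth, simply connected, one-ended manifold, and \textnormal{(d)} holds.
\end{claim}

\begin{proof}[Proof of Claim \ref{topology}]
The equations cut out a submanifold, so for smoothness we need only check that $T$ acts freely. Where $z=0$, the stabiliser of $q$ is the circle generated by $e_{1}$. At such points $y\geq mA_{1}$, so $\zeta_{2}\neq0$, and by \eqref{lattice} this circle acts freely on $\zeta_{2}$. The case $w=0$ is symmetric. The part of $M$ where $z,\,w,\,\zeta_{1},\,\zeta_{2}\neq0$ has complement of codimension at least two, and retracts onto a principal $T$-bundle over $\mathbb{P}^{a-1}\times\mathbb{P}^{b-1}$. Hence $\pi_{1}(M)$ is generated by orbits of $K_{1}$ and $K_{2}$, and these bound discs.

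Let $n=2$. The orbit space $M/T$ has four consecutive edges with isotropy $e_{1},\,K_{1},\,K_{2},\,e_{2}$. By \eqref{lattice} and \cite{OR}, $M$ is a plumbing of two plane bundles over $S^{2}$, each with Euler number $\pm m$. The determinant of the intersection form has absolute value $|\Gamma_{m}|=m^{2}+1$, so the two signs are opposite and the form is indefinite. On the other hand, by Theorem \ref{cds} an AC K\"ahler expander is a resolution of a cone, and so has negative-definite intersection form in its complex orientation \cite{Mumford}.
\end{proof}

We next build an approximate soliton. Let $g_{1}$ be the metric of Section \ref{ellipsoid} in the complex coordinates $(z,\,\bar{w})$, with $\beta_{j}=A_{1}$ on $\C^{a}$ and $\beta_{j}=mA_{1}$ on $\C^{b}$. Let $g_{2}$ be the one in the coordinates $(z,\,w)$, with $\beta_{j}=mA_{2}$ on $\C^{a}$ and $\beta_{j}=A_{2}$ on $\C^{b}$. Both have soliton potential $u$. Write $\xi_{i}$ for the function $\xi$ belonging to $g_{i}$. By the choice of $A_{i}$, we have $\{\xi_{i}=0\}=\{\ell_{i}=0\}$, and the vector field \eqref{K} equals $K_{i}$. By Lemma \ref{cap}, $g_{1}$ is therefore a smooth K\"ahler metric on $\{\ell_{2}>0\}\subset M$, and likewise $g_{2}$ on $\{\ell_{1}>0\}\subset M$. Rearranging \eqref{xi} gives
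\begin{equation}\label{ellxi}
\ell_{1}=\xi_{1}\left(1-\frac{(m-1)y}{m(mA_{1}+\xi_{1})}\right),
\end{equation}
and symmetrically for $\ell_{2}$. In particular, $\ell_{i}\leq\xi_{i}$.

It is convenient to multiply all metrics by $m$, so that the equation to be solved becomes $\Ric_{g}=\nabla^{2}f-\frac{1}{2m}g$. Set
$$s_{0}:=\tfrac{1}{4}\log m,\qquad s_{1}:=m^{3/4}.$$
On $\{s\leq3s_{1}\}$, both $x$ and $y$ equal $m(1+O(m^{-1/4}))$. This part of $M$ fibres over $\mathbb{P}^{a-1}\times\mathbb{P}^{b-1}$, with fibre coordinates $\zeta_{i}=\sqrt{\ell_{i}}e^{i\psi_{i}}$. Let $\vartheta_{1},\,\vartheta_{2}$ be the $1$-forms dual to $K_{1},\,K_{2}$ that vanish on the $g_{0}$-orthogonal complement of the $T$-orbits. Let $g_{\mathbb{P}^{a-1}}$ and $g_{\mathbb{P}^{b-1}}$ be the quotient metrics of the unit spheres. We define a smooth metric on $\{s\leq3s_{1}\}$ by
$$g_{\mathrm{in}}:=\sum_{i=1}^{2}\left(\frac{d\ell_{i}^{2}}{1-e^{-\ell_{i}}}+4(1-e^{-\ell_{i}})\vartheta_{i}^{2}\right)+4m\left(x\,g_{\mathbb{P}^{a-1}}+y\,g_{\mathbb{P}^{b-1}}\right).$$
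Fix a smooth function $\chi:\R\to[0,\,1]$ equal to $0$ on $(-\infty,\,1]$ and to $1$ on $[2,\,\infty)$. On $\{s\geq s_{0}\}$, let
$$g_{\mathrm{out}}:=m\big(g_{0}+\chi(\ell_{2})(g_{1}-g_{0})+\chi(\ell_{1})(g_{2}-g_{0})\big).$$
This equals $mg_{i}$ where $\ell_{i}\leq1$, so it is smooth. The approximate soliton and its error are the invariant tensors
$$\tilde{g}:=(1-\chi(s-s_{0}))g_{\mathrm{in}}+\chi(s-s_{0})g_{\mathrm{out}},\qquad E:=\Ric_{\tilde{g}}-\nabla_{\tilde{g}}^{2}u+\frac{1}{2m}\tilde{g}.$$

\begin{claim}\label{near}
Around any point of $\mathbb{P}^{a-1}\times\mathbb{P}^{b-1}$, there is a trivialisation of the bundle $\{s\leq3s_{1}\}$ over a unit ball in $\R^{2n-4}$ in which
$$\tilde{g}=g_{\Sigma}\oplus g_{\Sigma}\oplus|dt|^{2}+O(m^{-1/4}),$$
with all covariant derivatives of the product metric. The same holds for $g_{\mathrm{in}}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{near}]
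Let $t$ be normal coordinates on the base multiplied by $2m$. Use a fixed local section of $S^{2a-1}\times S^{2b-1}$, so that $\vartheta_{i}=d\psi_{i}+O(m^{-1})dt$. The assertion for $g_{\mathrm{in}}$ is then immediate. Next, $g_{0}$ equals
$$\frac{dx^{2}}{x}+\frac{dy^{2}}{y}+4x\left(\frac{m\vartheta_{1}+\vartheta_{2}}{p}\right)^{2}+4y\left(\frac{m\vartheta_{2}-\vartheta_{1}}{p}\right)^{2}+4x\,g_{\mathbb{P}^{a-1}}+4y\,g_{\mathbb{P}^{b-1}},$$
and \eqref{ellxi} gives $\xi_{i}/\ell_{i}=1+O(m^{-1})$. Hence, in the coordinates $(\ell_{1},\,\psi_{1},\,\ell_{2},\,\psi_{2},\,t)$ and up to errors $O(m^{-1/4})$ in every $C^{k}$, we have
$$mg_{0}=g_{\mathrm{cyl}}\oplus g_{\mathrm{cyl}}\oplus|dt|^{2},\qquad\xi_{i}=\ell_{i},\qquad d^{c}\xi_{i}=2d\psi_{i},\qquad\epsilon_{i}=e^{-\ell_{i}},$$
where $d^{c}\xi_{i}$ and $\epsilon_{i}$ are the data defining $g_{i}$. By \eqref{gbeta} and Lemma \ref{cap},
$$mg_{1}=g_{\Sigma}\oplus g_{\mathrm{cyl}}\oplus|dt|^{2}+O(m^{-1/4})\qquad\textrm{on $\{\ell_{2}\geq1\}$},$$
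and symmetrically for $mg_{2}$. Where $\ell_{1},\,\ell_{2}\geq2$, we have $g_{\mathrm{out}}=m(g_{1}+g_{2}-g_{0})$, and the cylindrical terms cancel. Where $\ell_{1}\leq2$ and $s\geq s_{0}$, both $g_{\mathrm{out}}-mg_{1}$ and the difference $g_{\Sigma}-g_{\mathrm{cyl}}$ in the second factor are $O(e^{-\ell_{2}})=O(m^{-1/4})$. The case $\ell_{2}\leq2$ is symmetric.
\end{proof}

For a tensor $B$ and a positive function $\tau$, write $B\lesssim\tau$ if $|\nabla^{k}B|_{\tilde{g}}\leq C_{k}(1+s)^{C_{k}}\tau$ for all $k\geq0$. Since $\ell_{i}\leq\xi_{i}$ and $u/m\leq C(1+s)$, Lemma \ref{uniform}(i) gives
\begin{equation}\label{far}
\tilde{g}-mg_{1}\lesssim e^{-\ell_{2}}\qquad\textrm{on $\{s\geq s_{0}+2,\ \ell_{2}\geq\tfrac{s}{3}\}$},
\end{equation}
and symmetrically. Together with Claim \ref{near}, this shows that $\tilde{g}$ is a complete metric whose volume form is uniformly comparable to that of $mg_{0}$. We normalise the weighted measure as
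$$d\mu:=m^{4-2n}e^{u-u_{0}}dv_{\tilde{g}}.$$
For invariant functions $\varphi\geq0$, integration in polar coordinates then yields, up to uniformly bounded factors,
\begin{equation}\label{measure}
\int_{M}\varphi\,d\mu\asymp\iint\varphi\,e^{u-u_{0}}\left(\frac{x}{m}\right)^{a-1}\left(\frac{y}{m}\right)^{b-1}d\ell_{1}d\ell_{2}.
\end{equation}
Let $\rho:=(m/u)^{1/2}$, so that $C^{-1}(1+s)^{-1/2}\leq\rho\leq1$.

\begin{claim}\label{charts}
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item For every $q\in M$, there is a local diffeomorphism $\Phi_{q}:B_{2}\subset\R^{2n}\to M$ with $\Phi_{q}(0)=q$ that is a uniform chart for $\rho(q)^{-2}\tilde{g}$. In it, $|s-s(q)|\leq1$ and the derivatives of positive order of the $\ell_{i}$ are bounded. For invariant $\varphi\geq0$,
\begin{equation}\label{local}
\int_{B_{2}}\Phi_{q}^{*}\varphi\leq C(1+s(q))^{C}e^{u_{0}-u(q)}\int_{\{|s-s(q)|\leq1\}}\varphi\,d\mu.
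\end{equation}
\item $E\lesssim\min\{m^{-1/4},\,e^{-s}\}$.
\item $\frac{1}{2}\Delta u+\frac{1}{4}|\nabla u|^{2}\geq\frac{1}{3}$ with respect to $\tilde{g}$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim \ref{charts}]
(i) If $s(q)\leq s_{1}$, use a small ball of fixed radius in the product of Claim \ref{near}. Then \eqref{local} follows from \eqref{measure}. If $s(q)>s_{1}$, use \eqref{far} and the charts of Lemma \ref{uniform}, shrunk by a fixed factor. Off a null set, these are at most $p$-to-one. This gives \eqref{local}, because $p\,m^{2n-4}\rho(q)^{-2n}$ is now bounded by a power of $s(q)$.

(ii) By \eqref{cigar}, the product in Claim \ref{near} satisfies $\Ric=\nabla^{2}s$. With \eqref{us}, this shows that $E=O(m^{-1/4})$ on $\{s\leq s_{0}+2\}$. It remains to prove that $E\lesssim e^{-s}$ on $\{s\geq s_{0}+2\}$. The expression $\mathcal{E}(g):=\Ric_{g}-\nabla_{g}^{2}u+\frac{1}{2m}g$ depends smoothly on the $2$-jet of $g$, and vanishes at $mg_{0}$, $mg_{1}$, and $mg_{2}$. If $\ell_{1}\leq2$ or $\ell_{2}\leq2$, then the bound follows from \eqref{far}. Otherwise $\tilde{g}=mg_{0}+k_{1}+k_{2}$, where $k_{i}:=m(g_{i}-g_{0})$ satisfies $k_{i}\lesssim e^{-\ell_{i}}$ and $k_{i}\geq-e^{-2}mg_{0}$. Thus
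$$E=\int_{0}^{1}\!\!\int_{0}^{1}\p_{t_{1}}\p_{t_{2}}\mathcal{E}(mg_{0}+t_{1}k_{1}+t_{2}k_{2})\,dt_{1}dt_{2}\lesssim e^{-\ell_{1}-\ell_{2}}.$$

(iii) On the product in Claim \ref{near}, $\frac{1}{2}\Delta s+\frac{1}{4}|\nabla s|^{2}\geq\frac{1}{2}$ by \eqref{cigar}. For $mg_{i}$, Lemma \ref{explicit} gives the lower bound $\frac{u}{4m}\geq\frac{1}{2}-O(m^{-1})$. Now apply Claim \ref{near} and \eqref{far}.
\end{proof}

Let $L:=L_{\tilde{g},u}$, and let $Q$ be its quadratic form with respect to $d\mu$. Write $\|\cdot\|$ for the norm of $L^{2}(d\mu)$. The next claim is the key estimate. After rescaling, Lemma \ref{kstable} only provides a spectral gap of size $\frac{1}{m}$. Near the crossing, where the error is concentrated, the gap is of size one.

\begin{claim}\label{coercive}
Every symmetric $2$-tensor $h\in H^{1}(d\mu)$, invariant or not, satisfies
$$Q(h)\geq\frac{1}{3m}\|h\|^{2}\qquad\textrm{and}\qquad Q(h)\geq\frac{1}{6}\|(1+s)^{-1}h\|^{2}.$$
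\end{claim}

\begin{proof}[Proof of Claim \ref{coercive}]
As $\tilde{g}$ is complete with bounded curvature, we may assume that $h$ has compact support.

Suppose first that $h$ is supported in $\{s\leq2s_{1}\}$. Let $\Pi_{i}$ be the $g_{\mathrm{in}}$-orthogonal projection onto the $\zeta_{i}$-directions. Set $h_{i}:=h(\Pi_{i}\cdot,\,\Pi_{i}\cdot)$ for $i=1,\,2$, and $h_{3}:=h-h_{1}-h_{2}$. By Claim \ref{near}, this splitting is orthogonal and parallel up to $O(m^{-1/4})$. So \eqref{cigar} gives
$$Q(h)\geq(1-Cm^{-1/4})\sum_{j=1}^{3}\|\nabla h_{j}\|^{2}-\sum_{i=1}^{2}\int e^{-\ell_{i}}|h_{i}|^{2}d\mu-Cm^{-1/4}\|h\|^{2}.$$
For $\varphi=\ell_{1}+\frac{1}{2}\ell_{2}$ we have, up to $O(m^{-1/4})$,
$$\Delta_{u}\varphi-|\nabla\varphi|^{2}=\tfrac{3}{2}-(1-e^{-\ell_{1}})-\tfrac{1}{4}(1-e^{-\ell_{2}})\geq e^{-\ell_{1}}+\tfrac{1}{4}.$$
Apply \eqref{hardy} to $h_{1}$ and $h_{3}$ with this $\varphi$, and to $h_{2}$ with $\ell_{2}+\frac{1}{2}\ell_{1}$. This yields $Q(h)\geq\frac{1}{5}\|h\|^{2}$.

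Suppose next that $h$ is supported in $\{s\geq s_{1},\,\ell_{2}\geq\frac{s}{3}\}$. Let $Q_{1}$ be the analogue of $Q$ for $mg_{1}$. With respect to this metric, $Q_{1}(h)\geq\frac{1}{m}\|h\|^{2}$ by Lemmas \ref{kstable} and \ref{explicit}, and $|\Rm|\leq Cm$ by Lemma \ref{uniform}. Hence $\|\nabla h\|^{2}+m\|h\|^{2}\leq Cm^{2}Q_{1}(h)$. By \eqref{far}, $\tilde{g}-mg_{1}=O(m^{-10})$ in $C^{2}$ on the support of $h$. It follows that
$$Q(h)\geq(1-Cm^{-8})Q_{1}(h)\geq\frac{1}{2m}\|h\|^{2}.$$
The same holds with the indices $1$ and $2$ exchanged.

Finally, choose $\chi_{0}^{2}+\chi_{1}^{2}+\chi_{2}^{2}=1$ subordinate to these three regions, with each $\chi_{j}$ a fixed smooth function of $s/s_{1}$ and $\ell_{1}/s$, and with $\chi_{0}=1$ on $\{s\leq s_{1}\}$. Since $|\nabla\ell_{i}|^{2}\leq C\rho^{-2}\leq C(1+\frac{s}{m})$, we have
$$|\nabla\chi_{j}|^{2}\leq C\left(\frac{1}{s_{1}^{2}}+\frac{1}{ms_{1}}\right)\leq Cm^{-3/2}.$$
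This is much smaller than $\frac{1}{m}$, so \eqref{ims} gives
$$Q(h)\geq\frac{1}{6}\int_{\{s\leq s_{1}\}}|h|^{2}d\mu+\frac{1}{3m}\int_{\{s\geq s_{1}\}}|h|^{2}d\mu.$$
Both inequalities follow.
\end{proof}

On invariant symmetric $2$-tensors, define the weighted H\"older norms
$$\|h\|_{k,\,\theta}:=\sup_{q\in M}e^{\theta s(q)}\left\|\rho(q)^{-2}\Phi_{q}^{*}h\right\|_{C^{k,1/2}(B_{1})}.$$
Because the charts are uniform, replacing $B_{1}$ by $B_{3/2}$ changes these norms by a uniformly bounded factor. As $\min\{m^{-1/4},\,e^{-s}\}\leq m^{-1/20}e^{-4s/5}$, Claim \ref{charts}(ii) gives
\begin{equation}\label{error}
\|E\|_{0,\,3/4}\leq Cm^{-1/20}.
\end{equation}

\begin{claim}\label{inverse}
On invariant tensors, $L$ has a linear right inverse $P$ satisfying $\|PF\|_{2,\,2/5}\leq C\|F\|_{0,\,3/4}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{inverse}]
Let $\|F\|_{0,\,3/4}=1$. By \eqref{us} and \eqref{measure},
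$$\|(1+s)F\|^{2}\leq C\iint(1+s)^{C}e^{-s/2}d\ell_{1}d\ell_{2}\leq C.$$
By Claim \ref{coercive} and the Lax--Milgram theorem, $Lh=F$ has a unique solution $h=:PF$ in $H^{1}(d\mu)$. It is invariant by uniqueness. Moreover,
$$\tfrac{1}{6}\|(1+s)^{-1}h\|^{2}\leq Q(h)\leq\|(1+s)F\|\,\|(1+s)^{-1}h\|,$$
so $\|(1+s)^{-1}h\|\leq C$. In the chart $\Phi_{q}$, the operator $\rho(q)^{2}L$ is uniformly elliptic with uniformly smooth coefficients. Interior Schauder estimates and \eqref{local} therefore give
$$\left\|\rho(q)^{-2}\Phi_{q}^{*}h\right\|_{C^{2,1/2}(B_{1})}\leq C(1+s(q))^{C}e^{-\frac{1}{2}(u(q)-u_{0})}+Ce^{-\frac{3}{4}s(q)}.$$
Since $u-u_{0}\geq\frac{9}{10}s$, the right-hand side is at most $Ce^{-\frac{2}{5}s(q)}$.
\end{proof}

When discussing behaviour at infinity, we fix $m$ and allow constants to depend on it. We write $B\in\mathcal{O}(\theta)$ if $B$ and all of its $g_{0}$-derivatives are $O(e^{-\theta'u})$ for every $\theta'<\theta$. By \eqref{uD}, Lemma \ref{uniform}, and Claim \ref{charts}(ii), the tensors $\tilde{g}-mg_{0}$, $\Rm_{\tilde{g}}$, and $E$ lie in $\mathcal{O}(1)$.

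\begin{claim}\label{solve}
There is a smooth invariant tensor $h\in\mathcal{O}(1)$ with $\|h\|_{2,\,2/5}\leq Cm^{-1/20}$ such that $g:=\tilde{g}+h$ satisfies
\begin{equation}\label{deturck}
\Ric_{g}-\frac{1}{2}\mathcal{L}_{X}g+\frac{1}{2m}g=0,
\end{equation}
where $X:=\nabla^{\tilde{g}}u+V$ and $V^{k}:=g^{ij}(\Gamma(g)_{ij}^{k}-\Gamma(\tilde{g})_{ij}^{k})$ is the DeTurck vector field.
\end{claim}

\begin{proof}[Proof of Claim \ref{solve}]
The left-hand side of \eqref{deturck} equals
$$E-\tfrac{1}{2}Lh+\tfrac{1}{2}(E\circ h+h\circ E)+\mathcal{N}(h).$$
Here $\mathcal{N}(h)$ is the usual Ricci--DeTurck remainder, a sum of terms $h*\nabla^{2}h$, $\nabla h*\nabla h$, and $\Rm_{\tilde{g}}*h*h$ with coefficients depending smoothly on $h$. Since $\rho^{-2}e^{-4s/5}\leq Ce^{-3s/4}$, for small $h$ and $h'$ we have
$$\|\mathcal{N}(h)-\mathcal{N}(h')\|_{0,\,3/4}\leq C\left(\|h\|_{2,\,2/5}+\|h'\|_{2,\,2/5}\right)\|h-h'\|_{2,\,2/5}.$$
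By \eqref{error} and Claim \ref{inverse}, the map $h\mapsto P(2E+E\circ h+h\circ E+2\mathcal{N}(h))$ is a contraction of a ball of radius $Cm^{-1/20}$ once $m$ is large. Its fixed point solves \eqref{deturck}. Elliptic regularity in the charts $\Phi_{q}$ shows that it is smooth and lies in $\mathcal{O}(\frac{2}{5})$.

To improve the decay, we use the following fact, valid for any tensor $B$ and $0<\theta\leq1$:
\begin{equation}\label{decay}
\textrm{if $B\to0$ at infinity and $\Delta_{u}B\in\mathcal{O}(\theta)$, then $B\in\mathcal{O}(\theta)$.}
\end{equation}
Indeed, for $0<\theta'<\theta$ we have $\Delta_{u}e^{-\theta'u}\leq-e^{-\theta'u}$ outside a compact set. Kato's inequality and the maximum principle then bound $|B|$ by a multiple of $e^{-\theta'u}$, and Schauder estimates at scale $u^{-1/2}$ control the derivatives. The equation for $h$ shows that $\Delta_{u}h\in\mathcal{O}(\frac{4}{5})$, so $h\in\mathcal{O}(\frac{4}{5})$. Repeating this once gives $h\in\mathcal{O}(1)$.
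\end{proof}

Let $Z:=X-\nabla^{g}u\in\mathcal{O}(1)$. Uniformly in $m$,
\begin{equation}\label{small}
(1+s)\left(|h|+|\nabla h|+|\nabla^{2}h|+|Z|\right)\leq Cm^{-1/20}e^{-s/3}.
\end{equation}
Hence Claim \ref{charts}(iii) implies that
\begin{equation}\label{potential}
\tfrac{1}{2}\Delta_{g}u+\tfrac{1}{4}|\nabla u|_{g}^{2}\geq\tfrac{1}{4}.
\end{equation}
The proof of the next claim adapts Perelman's argument that compact solitons are gradient \cite{Perelman}.

\begin{claim}\label{gradient}
$X=\nabla^{g}f$ for a smooth function $f$ with $f-u\in\mathcal{O}(1)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{gradient}]
All operators in this proof refer to $g$. By \eqref{potential} and \eqref{hardy} with $\varphi=\frac{u}{2}$, we have $\int|\nabla\phi|^{2}e^{u}\geq\frac{1}{4}\int\phi^{2}e^{u}$ for all functions $\phi\in H^{1}(e^{u}dv_{g})$. As $\sup|Z|$ is small, the bilinear form $\int\langle\nabla\phi-\phi Z,\,\nabla\phi'\rangle e^{u}$ is coercive on this space. Since $Z\in L^{2}(e^{u}dv_{g})$, we obtain a solution $\phi$ of
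\begin{equation}\label{phi}
\Div\left(e^{u}(\nabla\phi-(1+\phi)Z)\right)=0.
\end{equation}
Local estimates give $\phi\in\mathcal{O}(\frac{1}{2})$. Then \eqref{decay}, whose proof applies equally to $g$, gives $\phi\in\mathcal{O}(1)$. Testing \eqref{phi} against the compactly supported function $\min\{1+\phi,\,0\}$ and using coercivity, we see that $1+\phi\geq0$. The inequality is strict by the strong maximum principle.

Set $f:=u+\log(1+\phi)$ and $Y:=X-\nabla f\in\mathcal{O}(1)$. Then \eqref{phi} says that $\Div(e^{f}Y)=0$, and \eqref{deturck} says that
$$S:=\Ric-\nabla^{2}f+\frac{1}{2m}g=\frac{1}{2}\mathcal{L}_{Y}g.$$
Let $R$ denote the scalar curvature. By the contracted Bianchi identity, $\Div(e^{f}S)=e^{f}d\Psi$, where
$$\Psi:=\frac{R}{2}-\Delta f-\frac{|\nabla f|^{2}}{2}+\frac{f}{2m}+\frac{n}{m}.$$
This expression vanishes for the pair $(mg_{0},\,u)$, so $\Psi\in\mathcal{O}(1)$. There are thus no boundary terms in the computation
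$$\int|S|^{2}e^{f}=\int\langle S,\,\nabla Y\rangle e^{f}=-\int Y(\Psi)e^{f}=\int\Psi\Div(e^{f}Y)=0.$$
So $S=0$, and $Y$ is a Killing field with $Y(f)=0$. Differentiating $Y(f)=0$ gives $\nabla_{\nabla f}Y=\nabla_{Y}\nabla f$, and hence $\Delta_{f}Y=(\nabla^{2}f-\Ric)(Y)=\frac{1}{2m}Y$. As $Y\to0$ at infinity, the maximum principle shows that $Y=0$.
\end{proof}

We have shown that $(M,\,\frac{1}{m}g)$ is a complete expander with potential $f$, and that $\frac{1}{m}g-g_{0}\in\mathcal{O}(1)$. Since $u=\frac{r^{2}}{4}$, this proves (b). The remaining properties are unaffected by scaling, so we verify them for $g$.

\begin{claim}\label{positive}
Property \textnormal{(c)} holds.
\end{claim}

\begin{proof}[Proof of Claim \ref{positive}]
The scalar curvature satisfies the soliton identity $\Delta_{f}R+\frac{1}{m}R=-2|\Ric|^{2}\leq0$. By \eqref{small} and \eqref{potential},
$$\Delta_{f}e^{-u/2}=-\left(\tfrac{1}{2}\Delta u+\tfrac{1}{4}|\nabla u|^{2}+\tfrac{1}{2}Z(u)\right)e^{-u/2}\leq-\tfrac{1}{5}e^{-u/2}.$$
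The function $Re^{u/2}$ tends to zero at infinity. At a negative minimum of it, we would have $\Delta_{f}R\geq-\frac{1}{5}R>-\frac{1}{m}R$, a contradiction. Hence $R\geq0$. Along $\{s=0\}$, $R$ is close to $2$, so $R>0$ by the strong maximum principle.

The operator $-L_{g,f}$ is conjugate, via $e^{f/2}$, to a Schr\"odinger operator whose potential tends to $+\infty$. The bottom of its spectrum is therefore an eigenvalue $\lambda$. As $f-u$ is bounded, a corresponding eigentensor $k$ lies in $H^{1}(d\mu)$. Write $L_{g,f}=L_{g,u}+\nabla_{Z}$ and pair the eigenvalue equation with $k$, using the measure $d\mu':=m^{4-2n}e^{u-u_{0}}dv_{g}$. By \eqref{small},
\begin{equation}\label{eigen}
\lambda\int|k|_{g}^{2}d\mu'\geq Q(k)-Cm^{-1/20}\int e^{-s/3}\left(|\nabla k|^{2}+|k|^{2}\right)d\mu.
\end{equation}
Let $\eta:=\frac{1}{2}e^{-s/6}$. Since $Q\geq0$, formula \eqref{ims} for the pair $\eta,\,\sqrt{1-\eta^{2}}$ gives $Q(\eta k)\leq Q(k)+C\int|\nabla\eta|^{2}|k|^{2}d\mu$. We also have $|\nabla\eta|^{2}+\eta^{2}(1+|\Rm_{\tilde{g}}|)\leq C(1+s)^{-2}$. By Claim \ref{coercive}, the last integral in \eqref{eigen} is therefore at most $CQ(k)$. So the right-hand side of \eqref{eigen} is at least $\frac{1}{2}Q(k)>0$, and $\lambda>0$.
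\end{proof}

Only one part of Theorem \ref{main} remains.

\begin{claim}\label{holonomy}
The holonomy group of $g$ is $SO(2n)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{holonomy}]
The manifold $(M,\,g)$ is complete, non-compact, simply connected, and not flat, and its curvature tends to zero at infinity. Suppose that it splits as a non-trivial Riemannian product $M_{1}\times M_{2}$, with $M_{1}$ not flat. Curvature decay forces $M_{2}$ to be compact. Being simply connected, $M_{2}$ is then not flat, so $M_{1}$ is compact too, which is absurd. By de Rham's theorem, the holonomy is irreducible.

Since $R$ is positive and tends to zero, $g$ is not Einstein. By the Berger--Simons theorem, an irreducible simply connected manifold of dimension $2n$ that is not Einstein has holonomy $SO(2n)$ or $U(n)$ \cite[Chapter 10]{Besse}. In the second case, $(M,\,\frac{1}{m}g)$ would be an AC K\"ahler expander with tangent cone $(\mathcal{C}_{m},\,g_{0})$. This contradicts Theorem \ref{cds} and Lemma \ref{nomodel}.
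\end{proof}

\end{document}
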